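\documentclass[12pt]{amsart}
\usepackage[text={425pt,650pt},centering]{geometry}
\usepackage{esint,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ah}{\overline{\mathbf{a}}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Ah}{\overline{\mathbf{A}}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\emph{Step #1.}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal estimates for quasilinear homogenization]{Optimal estimates for quasilinear stochastic homogenization with a finite range of dependence}
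\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homogenization estimates of optimal order for uniformly monotone equations whose coefficients have a finite range of dependence. These are the sharp $L^2$ rate for the Dirichlet problem and the central limit scaling of the correctors. For nonlinearities which are only Lipschitz, the latter holds at almost every slope, up to an arbitrarily small loss of exponent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Informal summary of results}

This paper is about the speed of homogenization for quasilinear elliptic equations
\begin{equation}\label{e.pde}
-\nabla\cdot\a\left(\nabla u^\ep,\tfrac x\ep\right)=f\quad\mbox{in }U\subseteq\Rd ,
\end{equation}
where $\a$ is Lipschitz and uniformly monotone in its first variable, and its dependence on the second is random, stationary and of finite range. We show that, for smooth~$\a$, the $L^2$ error in the Dirichlet problem is of order $\ep$ if $d\geq3$ and $\ep|\log\ep|^{1/2}$ if $d=2$. Under much weaker regularity, we show that averages at scale $t$ of the gradient and the flux of a corrector fluctuate at order $t^{-d/2}$.

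\smallskip

For linear equations these rates are known, and they cannot be improved. The optimal theory began with the work of Gloria and Otto~\cite{GO1}, based on spectral gap inequalities. A finite range of dependence does not provide such an inequality, and that case was settled later, by renormalization, by Armstrong, Kuusi and Mourrat~\cite{AKM1,AKM2} and by Gloria and Otto~\cite{GO2}.

\smallskip

For nonlinear equations with a finite range of dependence, Armstrong and Smart~\cite{AS} and Armstrong and Mourrat~\cite{AM} obtained a rate $\ep^\alpha$ with a small, unspecified exponent~$\alpha$. Much of the later work was aimed at closing the gap with the linear theory. Armstrong and Daniel~\cite{AD} proved Calder\'on-Zygmund estimates with a view to controlling the two-scale expansion. Armstrong, Ferguson and Kuusi~\cite{AFK1,AFK2} developed a regularity theory for the linearized equations, and announced in~\cite{AFK1} a sequel on optimal estimates. To our knowledge that sequel has not appeared, and $\ep^\alpha$ has remained the best rate in this setting.

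\smallskip

The closest result to ours is that of Fischer and Neukamm~\cite{FN}; see also~\cite{H,CG}. Assuming a spectral gap inequality and regularity at the microscopic scale, they proved the optimal rates in the whole space, with stretched exponential moments. In bounded domains they obtained half of the optimal exponent. Their hypotheses allow long-range correlations and are not comparable with ours. Besides dispensing with the spectral gap, the results below reach the full rate in bounded domains, give almost Gaussian tails for the correctors, and cover nondifferentiable nonlinearities.

\smallskip

The proof does not use large-scale regularity. We approximate the corrector by adding to its equation a mass term which acts only on wavelengths larger than~$r$, and we follow the approximation as $r$ doubles. The size of each increment is controlled by an average of the \emph{homogenization commutator} of Duerinckx, Gloria and Otto~\cite{DGO}, formed here with the derivative of the effective nonlinearity. Since the increment almost solves a linear equation which homogenizes, its own contribution to the commutator is of lower order. A discrete Gronwall inequality then gives the exponent~$d/2$. That the commutator is more local than the corrector is the idea behind~\cite{GO2} and, in variational form,~\cite{AKM1}. That homogenization commutes with linearization is due to~\cite{AFK1}. The low-frequency mass is what lets us combine these ideas in every dimension: it keeps the equation monotone, whereas the usual mass term would create an error of order at least~$1/r$.

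\subsection{Statement of the main results}

We work in the setting of~\cite{AD}. Let $d\geq2$ and $\Lambda\geq1$. Let $\Omega$ be the set of measurable $\a:\Rd\times\Rd\to\Rd$ with $\a(0,x)=0$ and
\[
|\a(\xi,x)-\a(\xi',x)|\leq\Lambda|\xi-\xi'|,\qquad
(\xi-\xi')\cdot(\a(\xi,x)-\a(\xi',x))\geq\Lambda^{-1}|\xi-\xi'|^2 .
\]
For a Borel set $V$, let $\F_V$ be generated by the maps $\a\mapsto\int_V\a(\xi,x)g(x)\,dx$, with $\xi\in\Rd$ and $g\in C_c^\infty(\Rd)$. Fields which agree for almost every $x$ are identified, so that $(\Omega,\F_{\Rd})$ is a standard Borel space. The law $\P$ of $\a$ always satisfies:
\begin{enumerate}
\item[(P1)] $\P$ is invariant under translations by $\Zd$;
\item[(P2)] $\F_V$ and $\F_{V'}$ are independent whenever $\dist(V,V')\geq1$.
\end{enumerate}
Two of the theorems need more regularity. Let $\gamma\in(0,1]$, and let $D$ denote the derivative in $\xi$. Put $n:=1$ if $d\geq3$ and $n:=3$ if $d=2$. The following conditions, when assumed, are to hold almost surely:
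\begin{enumerate}
\item[(A1)] $|D\a(\xi,x)-D\a(\xi',x)|\leq\Lambda|\xi-\xi'|^\gamma$;
\item[(A2)] for $1\leq j\leq n$, we have $|D^j\a|\leq\Lambda$ and
\[
|D^j\a(\xi,x)-D^j\a(\xi',x')|\leq\Lambda\left(|\xi-\xi'|+|x-x'|^\gamma\right).
\]
\end{enumerate}

For a $\Zd$--stationary field $F$ we write $\av F:=\E\int_{[0,1]^d}F$. We recall from the qualitative theory (see~\cite{FN,JKO}) that for each $\xi\in\Rd$ there is a unique stationary gradient field $X=X(\cdot,\xi)$ with $\av{|X|^2}<\infty$ and $\av X=\xi$ whose flux $Q:=\a(X,\cdot)$ is divergence-free. The effective nonlinearity $\ah(\xi):=\av Q$ is Lipschitz and uniformly monotone, with constants depending only on $\Lambda$.

\smallskip

Write $g^{(t)}:=t^{-d}g(\cdot/t)$, and fix an even $\rho\in C_c^\infty(B_1)$ with $\rho\geq0$ and $\int\rho=1$. The letters $\ell,r,R,L$ always denote elements of $\{1,2,4,\ldots\}$. We set
\[
S_rv:=r^{-2}\rho^{(r)}*\rho^{(r)}*v
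\]
and define the \emph{screened corrector} $\phi_r=\phi_r(\cdot,\xi)$ as the unique uniformly locally $H^1$ solution (see Section~\ref{s.ren}) of
\begin{equation}\label{e.screened}
S_r\phi_r=\nabla\cdot Q_r\quad\mbox{in }\Rd,\qquad X_r:=\xi+\nabla\phi_r,\qquad Q_r:=\a(X_r,\cdot).
\end{equation}
Finally, let $\mu(t):=1$ if $d\geq3$ and $\mu(t):=\log^{1/2}(2+t)$ if $d=2$.

\begin{theorem}[optimal error for the Dirichlet problem]\label{t.error}
Assume~{\rm(A2)}. Let $U$ be a bounded $C^2$ domain and $M\geq1$. There exist $s>0$ and $C\geq1$, depending only on $(U,M,d,\Lambda,\gamma)$, with the following property. Let $\ep\in(0,\frac12]$ and $\|u\|_{W^{2,\infty}(U)}\leq M$, and let $u^\ep\in u+H^1_0(U)$ solve~\eqref{e.pde} with $f=-\nabla\cdot\ah(\nabla u)$. Define the two-scale expansion
\[
\widetilde u^\ep(x):=u(x)+\ep\phi_L\left(\tfrac x\ep,\nabla u(x)\right),\qquad \ep^{-1}\leq L<2\ep^{-1}.
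\]
Then there is a random variable $\X\geq0$ with $\E[\exp(\X^s)]\leq C$ such that
\begin{align}
\|u^\ep-u\|_{L^2(U)}+\left\|\dist(\cdot,\partial U)\nabla(u^\ep-\widetilde u^\ep)\right\|_{L^2(U)}&\leq\X\ep\mu(1/\ep),\label{e.L2}\\
\|u^\ep-u\|_{L^\infty(U)}&\leq\X\ep|\log\ep|^C.\label{e.Linf}
\end{align}
\end{theorem}

For a random variable $Y$ we write $Y=\O_s(\theta)$ if $\|Y\|_{L^m(\P)}\leq m^{1/s}\theta$ for every $m\geq2$. Up to a constant factor in $\theta$, this says that $\E[\exp(|Y/\theta|^s)]\leq2$. A bound on a random field means the same bound on its value at each point. The next two theorems need no continuity in~$x$.

\begin{theorem}[central limit scaling of the correctors]\label{t.clt}
Assume~{\rm(A1)}. Let $s\in(1,2)$, $M\geq1$, and let $g$ be a Schwartz function. There exists $C(s,M,g,d,\Lambda,\gamma)$ such that, for every $|\xi|\leq M$ and $t\geq1$,
\[
\big|g^{(t)}*(X-\xi)\big|+\big|g^{(t)}*(Q-\ah(\xi))\big|=\O_s\big(Ct^{-d/2}\big).
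\]
\end{theorem}

\begin{theorem}[Lipschitz nonlinearities]\label{t.lip}
Assume only {\rm(P1)} and {\rm(P2)}. For Lebesgue-almost every $\xi\in\Rd$ the following holds. For every $\lambda<d/2$, $m<\infty$ and Schwartz function $g$, there exists $C<\infty$ such that, for every $t\geq1$,
\[
\big\|g^{(t)}*(X-\xi)\big\|_{L^m(\P)}+\big\|g^{(t)}*(Q-\ah(\xi))\big\|_{L^m(\P)}\leq Ct^{-\lambda}.
\]
If almost surely $\a(\cdot,x)$ is differentiable for almost every $x$, then this holds for every~$\xi$.
\end{theorem}

The proofs of Theorems~\ref{t.clt} and~\ref{t.lip} apply without change to uniformly monotone systems. The exponent $s$ in Theorem~\ref{t.error} and the power of the logarithm in~\eqref{e.Linf} are not optimized. The constant in Theorem~\ref{t.lip} depends on $\xi$ and $\P$ in a way we do not quantify, and we do not know whether exceptional slopes occur.

\smallskip

We close with some notation. The positive constants $C,c,\alpha$ may change from line to line, and never depend on a length scale or a base point. We write $Y=\O(\theta)$ for $Y=\O_c(C\theta)$, and
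\[
Y\prec_t\theta\quad\mbox{for}\quad Y=\O\big(\theta\log^C(2+t)\big).
\]
By the inequalities of Minkowski and H\"older, such bounds can be added, multiplied, raised to powers and integrated against deterministic measures. Sums and $L^2$ averages preserve the exponent $s$ in $\O_s$. The maximum of $N$ variables which are $\O(\theta)$ is $\prec_N\theta$. We abbreviate
\[
[F]_{p,t}(x):=\Big(\fint_{B_t(x)}|F|^p\Big)^{1/p},\qquad[F]_t:=[F]_{2,t},\qquad\nabla_rv:=(\nabla v,v/r).
\]
A \emph{bump} on $B_t(x)$ is a function $g\in C_c^\infty(B_t(x))$ with $|\nabla^jg|\leq t^{-j}$ for $j=0,1,2$. A matrix field $\B$ is \emph{elliptic} if $|\B|\leq\Lambda$ and $\xi\cdot\B\xi\geq\Lambda^{-1}|\xi|^2$ for all $\xi$. For any two vector fields $V,V'$ there is an elliptic $\B$ with
\begin{equation}\label{e.diff}
\a(V,\cdot)-\a(V',\cdot)=\B(V-V').
\end{equation}
Indeed, if $q$ is the left side and $v=V-V'\neq0$, take $\B=|v|^{-2}((q\cdot v)\mathrm{Id}+q\otimes v-v\otimes q)$.

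\section{Proof of Theorem~\ref{t.error}}

The probabilistic input to Theorem~\ref{t.error} is collected in the following proposition, which is proved in Section~\ref{s.lin}. Its first part provides a flux corrector, as in~\cite{GNO,FN}. Its second part says that a small perturbation of a corrector responds, on average, through the matrix $D\ah(\xi)$.

\begin{proposition}\label{p.main}
Assume~{\rm(A2)} and let $M\geq1$. Then $D\ah$ is Lipschitz on $B_M$, and the following hold for every $L$ and $|\xi|\leq M$. All constants depend only on $(M,d,\Lambda,\gamma)$.

{\rm(i)} There are a skew-symmetric matrix field $\sigma_L$ and a vector field $\tau_L$ such that $Q_L=\ah(\xi)+\nabla\cdot\sigma_L+\tau_L$. The fields $\phi_L$ and $\sigma_L$ are $C^1$ in $(x,\xi)$, and
\[
|X_L|+|DX_L|=\O(1),\qquad|\phi_L|+|D\phi_L|+|D\sigma_L|+L|\tau_L|=\O(\mu(L)).
\]

{\rm(ii)} For every $r\leq L$ and ball $B=B_r(x)$, there are a random variable $Z\prec_rr^{-1}$ and a random field $Y=\O(1)$ such that, for every bump $g$ on $B$, every $v\in H^1(B)$ and every divergence-free $q\in L^2(B;\Rd)$,
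\[
\Big|\fint_Bg\,\big(q-D\ah(\xi)\nabla v\big)\Big|\leq Z\big([q]_r+[\nabla v]_r\big)(x)+\fint_BY\,\big|q-D\a(X_L,\cdot)\nabla v\big|.
\]
\end{proposition}

Because of the boundary layer, part~(i) and the energy estimate give only the square root of the rate in~\eqref{e.L2}. For linear equations the full rate is recovered by duality; see~\cite{Su} and~\cite[Chapter~6]{AKM2}. We do the same for the linearized equation. The linearization error is quadratic in the gradient of the boundary layer, so its integral has just the right size. The work lies in showing that it does not concentrate.

\begin{proof}[Proof of Theorem~\ref{t.error}]
Extend $u$ to $\Rd$ with $W^{2,\infty}$ norm at most $CM$. Put $h:=\ep\mu(1/\ep)$ and $\dd:=\dist(\cdot,\partial U)$. We write $\phi^\ep(x):=\phi_L(x/\ep,\nabla u(x))$, define $X^\ep$ and $\sigma^\ep$ in the same way, and omit the argument $x/\ep$ of $\a$. The letter $Y$ denotes a nonnegative random field with $Y=\O(1)$, which may change from line to line.

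\step1 We prove~\eqref{e.Linf}. As $\sigma^\ep$ is skew-symmetric, the field
\[
q:=\ah(\nabla u)+\nabla\cdot(\ep\sigma^\ep)-\a(\nabla u^\ep)
\]
is divergence-free in $U$. By the chain rule and Proposition~\ref{p.main}(i),
\begin{equation}\label{e.q}
q=\a(X^\ep)-\a(\nabla u^\ep)+\O(h),\qquad\nabla\widetilde u^\ep=X^\ep+\O(h).
\end{equation}
By~\eqref{e.diff}, there are an elliptic $\B$ and a field $F=\O(h)$ such that
\begin{equation}\label{e.twoscale}
\nabla\cdot\big(\B\nabla(\widetilde u^\ep-u^\ep)+F\big)=0\quad\mbox{in }U.
\end{equation}
Morrey's inequality shows that the supremum of $|\ep\phi^\ep|$ on a cube of side $\ep$ is $\O(h)$. Hence $\sup_U|\ep\phi^\ep|\prec_L\ep$. The maximum principle~\cite[Theorem~8.16]{GT} gives
\[
\|\widetilde u^\ep-u^\ep\|_{L^\infty(U)}\leq\sup_{\partial U}|\ep\phi^\ep|+C\|F\|_{L^{2d}(U)}\prec_L\ep ,
\]
and~\eqref{e.Linf} follows.

We have $\|\ep\phi^\ep\|_{L^2(U)}=\O(h)$. Testing~\eqref{e.twoscale} with $\dd^2(\widetilde u^\ep-u^\ep)$, we see that~\eqref{e.L2} will follow from
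\begin{equation}\label{e.goal}
\|z\|_{L^2(U)}=\O(h),\qquad\mbox{where}\quad z:=u+\min\{1,\dd/h\}\,\ep\phi^\ep-u^\ep\in H^1_0(U).
\end{equation}
We already know that $\|z\|_{L^\infty}\prec_Lh$, so we may assume that $h\leq c$.

\step2 We estimate $\nabla z$. For a small $\beta\in(0,\frac14]$, put
\[
t:=h^{1/2},\qquad b:=h+(1+\dd/h)^{-2},\qquad\omega:=(1+\dd/h)^\beta ,
\]
and extend $z$ and $b$ by zero outside $U$. Then $\int_U\omega b^2\leq Ch$ and $\fint_{B_{2t}(x)}\omega b\leq Ct$ for every $x$, while $b\leq2h$ where $\dd\geq t$. Proposition~\ref{p.main}(i) gives $|\nabla z-X^\ep+\nabla u^\ep|\leq Yb$. Thus, by~\eqref{e.q} and~(A2),
\begin{equation}\label{e.zeq}
|q-\B\nabla z|\leq Yb,\qquad|q-D\a(X^\ep)\nabla z|\leq Yb+C|\nabla z|^2.
\end{equation}
Let $\theta$ be a Lipschitz function. We have $|\nabla\omega|\leq\beta\omega/\dd$. If $\beta$ is small, Hardy's inequality for $\omega^{1/2}\theta z$ therefore yields $\int_U\omega\theta^2z^2\dd^{-2}\leq C\int_U\omega|\nabla(\theta z)|^2$. We test $\nabla\cdot q=0$ with $\omega\theta^2z$ and use this to absorb the term containing $\nabla\omega$. For a small $\beta(U,d,\Lambda)$, now fixed, we get
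\[
\int_U\omega\theta^2|\nabla z|^2\leq C\int_U\omega\left(\theta^2Y^2b^2+|\nabla\theta|^2z^2\right).
\]
The Caccioppoli and Meyers estimates up to the boundary give an exponent $p>2$ such that $[\nabla z]_{p,t}\leq C(t^{-1}\|z\|_{L^\infty}+[Yb]_{p,2t})$. Since $t^{-1}\|z\|_{L^\infty}\prec_Lt$ and $\omega\leq Ct^{-1/2}$ in $U$, these inequalities imply, for every $x\in U$,
\begin{gather}
\int_U\omega|\nabla z|^2=\O(h),\qquad\fint_{B_t(x)}\left(\omega|\nabla z|^2+|\nabla z|^p\right)=\O(t),\label{e.z1}\\
[\nabla z]_{p,t}(x)\prec_Lt\quad\mbox{if }\dd(x)\geq3t.\label{e.z2}
\end{gather}

\step3 Given any $Y$, let $W:=Y(b+\omega^{1/4}|\nabla z|^2)$. We claim that
\begin{equation}\label{e.trace}
\sup\Big\{\int_UW\,[\Theta]_{2t}\,:\,\|\Theta\|_{H^1(\Rd)}\leq1\Big\}=\O(h).
\end{equation}
Cover $U$ by balls $B_t(x_i)$ with $t$-separated centers $x_i\in U$, and let $W_i$ be the mean of $W$ on $B_t(x_i)$. The integral in~\eqref{e.trace} is at most $C\sum_it^dW_i[\Theta]_{3t}(x_i)$. By the trace inequality,
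\begin{equation}\label{e.layer}
\|\Theta\|_{L^2(\{\dd<\delta\})}\leq C\delta^{1/2}\|\Theta\|_{H^1(\Rd)}\quad\mbox{for every }\delta>0.
\end{equation}
By Cauchy-Schwarz it thus suffices to show that
\begin{equation}\label{e.twosums}
\sum_{\dd(x_i)<3t}t^dW_i^2=\O(t^3)\qquad\mbox{and}\qquad\sum_{\dd(x_i)\geq3t}t^dW_i^2=\O(h^2).
\end{equation}
Distinguishing the cases $Y\leq\omega^{3/4}$ and $Y>\omega^{3/4}$, and using Young's inequality and $\omega^{-2/\beta}\leq b$ in the second, we find
\[
Y\omega^{1/4}|\nabla z|^2\leq\omega|\nabla z|^2+|\nabla z|^p+Y^Cb .
\]
Hence $W_i=\O(t)$ by~\eqref{e.z1}. This gives the first bound in~\eqref{e.twosums}, since that sum has at most $Ct^{1-d}$ terms. If $\dd(x_i)\geq3t$, then $W_i\leq\O(h)+[Y\nabla z]_t[\omega^{1/4}\nabla z]_t(x_i)$. The maximum of $[Y\nabla z]_t(x_i)$ over these $i$ is $\prec_Lt$, by~\eqref{e.z2} and H\"older's inequality. Also $\omega\geq t^{-\beta}$ on these balls, so that $\sum t^d[\omega^{1/4}\nabla z]^2_t(x_i)=\O(t^{\beta/2}h)$ by~\eqref{e.z1}. The factor $t^{\beta/2}$ absorbs the logarithms, and the second bound follows.

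\step4 We conclude by duality. Let $\zeta\in H^1_0(U)$ solve $-\nabla\cdot(D\ah(\nabla u)^{\mathsf T}\nabla\zeta)=z$. The coefficients are Lipschitz, so by~\cite[Theorem~8.12]{GT} the field $\nabla\zeta$ has an extension $\Theta$ with $\|\Theta\|_{H^1(\Rd)}\leq C\|z\|_{L^2}$. Since $q$ is divergence-free,
\[
\|z\|_{L^2}^2=-\int_U\Theta\cdot E,\qquad E:=q-D\ah(\nabla u)\nabla z .
\]
By~\eqref{e.zeq} and~\eqref{e.z1}, $\|E\|_{L^2(U)}=\O(t)$.

Take a Whitney-type family of balls $B^j=B_{\ep r_j}(y_j)\subseteq U\cap\{\dd>h\}$ with bounded overlap, such that $c\min\{\dd,t\}\leq\ep r_j\leq\min\{\dd,t\}$ on $B^j$. Take also functions $\chi_j\geq0$ such that $c\chi_j$ is a bump on $B^j$ and $\sum\chi_j\leq1$, with equality on $U\cap\{\dd>Ch\}$. Let $e_j$ be the mean of $\Theta$ on $B_t(y_j)$. Then $|e_j|\leq C[\Theta]_{2t}$ on $B^j$. By~\eqref{e.layer} and Poincar\'e's inequality, $\|\Theta-\sum\chi_je_j\|_{L^2(U)}\leq Ct\|\Theta\|_{H^1}$. Therefore
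\begin{equation}\label{e.dual}
\|z\|_{L^2}^2\leq\O(h)\|\Theta\|_{H^1}+\sum_j|e_j|\Big|\int\chi_jE\Big| .
\end{equation}

Put $\xi_j:=\nabla u(y_j)$. On $B^j$ we have $|D\ah(\nabla u)-D\ah(\xi_j)|+|X^\ep-X_L(\cdot/\ep,\xi_j)|\leq Yt$. Proposition~\ref{p.main}(ii), rescaled, and~\eqref{e.zeq} now give
\[
\Big|\fint_{B^j}\chi_jE\Big|\leq Z_j\Big(\fint_{B^j}|\nabla z|^2+Yb^2\Big)^{1/2}+\fint_{B^j}Y\left(b+t|\nabla z|+|\nabla z|^2\right),
\]
where $Z_j^2=\O(r_j^{-2+\beta/4})$. On $B^j$, the function $N:=\min\{\dd,t\}/h$ satisfies $r_j\geq cN$, $\omega\geq N^\beta$ and $N^{-2}\leq Cb$. Hence $\omega^{-1/4}(Z_j^2+t^2)=\O(b)$ there. Moreover $\omega$ is comparable to a constant on $B^j$, and $\omega^{1/4}b\leq C$. By Young's inequality,
\[
\Big|\int\chi_jE\Big|\leq\int_{B^j}Y\big(b+\omega^{1/4}|\nabla z|^2\big).
\]
As the overlap is bounded, the same $Y$ can be used for all $j$. Then~\eqref{e.dual} and~\eqref{e.trace} give $\|z\|^2_{L^2}\leq\O(h)\|z\|_{L^2}$, which is~\eqref{e.goal}.
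\end{proof}

\section{The renormalization argument}\label{s.ren}

In this section we prove Theorem~\ref{t.clt}. Throughout, $|\xi|\leq M$, and (A1) is used only where stated. We write $\ee(x):=\exp(-c|x|)$, where $c$ may decrease from line to line. Constants in estimates for a Schwartz function $g$ depend on finitely many of its seminorms. We begin with a deterministic estimate.

\begin{lemma}\label{l.det}
There exists $p(d,\Lambda)>2$ with the following property. Let $\B$ be elliptic, let $v$, $\nabla v$, $F$ and $f$ be uniformly locally square integrable, and suppose that $S_rv-\nabla\cdot\B\nabla v=\nabla\cdot F+f/r$ in $\Rd$. Then, for $p_1\in\{2,p\}$,
\[
[\nabla_rv]_{p_1,r}\leq C\ee^{(r)}*\left([F]_{p_1,r}+[f]_r\right).
\]
\end{lemma}

\begin{proof}
By scaling, take $r=1$. For $w\in H^1(\Rd)$ we have the coercivity estimate
\[
\|w\|_{L^2}^2\leq2\|\rho*w\|_{L^2}^2+2\|w-\rho*w\|_{L^2}^2\leq2\int wS_1w+2\|\nabla w\|_{L^2}^2 .
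\]
Let $\theta:=\exp(-\delta|\cdot-x|)$. The kernel of $S_1$ is supported in $B_2$, so $\|\theta S_1v-S_1(\theta v)\|_{L^2}\leq C\delta\|\theta v\|_{L^2}$. Testing the equation with $\theta^2v$ and taking $\delta$ small, we obtain
\[
\|\theta\nabla_1v\|_{L^2}\leq C\big\|\theta(|F|+|f|)\big\|_{L^2}\leq C\ee*([F]_1+[f]_1)(x).
\]
The case $p_1=p$ follows from Sobolev's inequality and the interior Meyers estimate in $B_2(x)$, applied with the source term $f-S_1v\in L^2$.
\end{proof}

We fix this $p$ and set $\kappa:=\frac d2-\frac dp>0$. If $\xi$ is replaced by $\xi\mathbf 1_{B_N}$, then~\eqref{e.screened} has a solution in $H^1(\Rd)$ by the Browder-Minty theorem. By the lemma and~\eqref{e.diff}, these solutions converge as $N\to\infty$. The limit $\phi_r$ is unique, hence stationary, and
\begin{equation}\label{e.apriori}
[\nabla_r\phi_r]_{p,r}\leq C|\xi|,\qquad[X_r(\cdot,\xi)-X_r(\cdot,\xi')]_{p,r}\leq C|\xi-\xi'| .
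\end{equation}
Linear screened equations are solved in the same way. Averaging~\eqref{e.screened} gives $\av{\phi_r}=0$. We define
\[
w_r:=\phi_{2r}-\phi_r,\qquad f_r:=r(S_r-S_{2r})\phi_r .
\]
Subtracting the equations at scales $r$ and $2r$ and applying Lemma~\ref{l.det}, we get
\begin{equation}\label{e.w}
S_{2r}w_r-\nabla\cdot(Q_{2r}-Q_r)=f_r/r,\qquad[\nabla_rw_r]_{p,r}\leq C\ee^{(r)}*[f_r]_r .
\end{equation}

We record two elementary bounds for a Schwartz function $g$. By H\"older's inequality on balls of radius $r$, for $0<t\leq r$,
\begin{equation}\label{e.down}
[F]_{p,r}=\O_s(\theta)\quad\implies\quad|g^{(t)}*F|+[F]_{p,t}=\O_s\big(C(r/t)^{d/p}\theta\big),
\end{equation}
and likewise for $L^m(\P)$ norms. If $F$ is stationary, then $\E F$ is periodic, and its Fourier series shows that
\begin{equation}\label{e.periodic}
\big|g^{(t)}*(\E F-\av F)\big|\leq Ct^{-d}\av{|F|}\quad\mbox{for }t\geq1.
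\end{equation}

\smallskip

The iteration starts from a suboptimal rate. Such rates are known from~\cite{AS,AM}. We give a short proof of the version we need, which combines the corridors of~\cite{AS} with Meyers' estimate and concentration, in the spirit of Naddaf and Spencer~\cite{NS}.

Consider a family $(F_r)$ of stationary fields, defined for all $\a\in\Omega$, or for all $\a$ satisfying~(A1). We call it \emph{stable} if $[F_r]_r\leq C$ and
\[
[F_r(\a)-F_r(\a')]_r\leq C\big(\ee^{(r)}*\mathbf 1_V\big)^c\quad\mbox{whenever $\a=\a'$ outside $V$}.
\]
We call a family of fields $0\leq Y_r\leq C$ \emph{small} if, for every $\nu<d$, there are $\alpha>0$ and $C$ such that
\[
\sup_x\P\left[Y_r(x)>Cr^{-\alpha}\right]\leq C\exp(-r^\nu).
\]
A small family is $\O(r^{-\alpha})$. Smallness is preserved by translations, finite sums, positive powers and, by Markov's inequality, convolution with $\ee^{(r)}$. We also use the weak norm
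\[
[F]_{-,r}(x):=\sup\Big\{\Big|\fint_{B_r(x)}Fv\Big|\,:\,v\in H^1_0(B_r(x)),\ r[\nabla v]_r(x)\leq1\Big\}.
\]

\begin{lemma}\label{l.rough}
If $(F_r)$ is stable, then $[F_r-\av{F_r}]_{-,r}$ is small.
\end{lemma}

\begin{proof}
We may assume that $F_r$ is scalar and $r$ is large. Fix $x$, $\nu<d$ and a real function $|v|\leq1$. Let $Z(\a):=\fint_{B_r(x)}F_rv$ and $N:=r^{(d-\nu)/(d+3)}$. Let $\square_i$ be the cubes of side $N-1$ centered at the points of $N\Zd\cap B_{r^2}(x)$. Define $\widetilde\a:=\a$ on these cubes and $\widetilde\a(\xi,\cdot):=\xi$ elsewhere. By stability, $|Z(\a)-Z(\widetilde\a)|\leq CN^{-c}$.

The restrictions of $\a$ to the cubes are independent. We give their product space the Hamming distance with weights $\lambda_i:=\ee^{(r)}*\mathbf 1_{\square_i}(x)$, so that $\sum\lambda_i^2\leq C(N/r)^d$. By the bounded differences inequality~\cite{McD}, two events at distance at least $\delta$ satisfy $\P[E]\P[E']\leq\exp(-\delta^2/\sum\lambda_i^2)$. By stability, $Z(\widetilde\a)$ changes by at most $CN^{-c}$ between configurations at distance at most $1/N$. Hence $Z$ is within $CN^{-c}$ of a median of $Z(\widetilde\a)$ outside an event of probability $4\exp(-cNr^\nu)$. As $Z$ is bounded, the median may be replaced by $\E Z$.

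Expanding the test function in a Fourier series on $x+[-r,r]^d$, we have, for any $F$ and $K\geq1$,
\[
[F]_{-,r}(x)\leq C\sum_{k\in\Zd,\,|k|\leq K}\Big|\fint_{B_r(x)}F(y)e^{i\pi k\cdot y/r}\,dy\Big|+CK^{-1}[F]_r(x).
\]
Take $F=F_r-\av{F_r}$. Then $\E F$ is periodic with mean zero, so the expectation of each integral is at most $CK/r$ in modulus. Outside an event of probability $CK^d\exp(-cNr^\nu)$, the right side is thus at most $CK^d(N^{-c}+K/r)+C/K$. We choose $K$ to be a small power of $r$.
\end{proof}

The families $\nabla_r\phi_r$ and $Q_r$ are stable. Indeed, $\phi_r(\a)-\phi_r(\a')$ satisfies the equation of Lemma~\ref{l.det} with $f=0$ and $|F|\leq2\Lambda|X_r|\mathbf 1_V$, and we use~\eqref{e.apriori} and the inequalities of H\"older and Jensen. Testing $\phi_r/r$ against a cutoff of itself gives $[\phi_r/r]^2_{r/2}\leq C[\phi_r/r]_{-,r}$. By Lemma~\ref{l.rough} and~\eqref{e.w},
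\begin{equation}\label{e.small}
[\phi_r/r]_r,\quad[f_r]_r\quad\mbox{and}\quad[\nabla_rw_r]_{p,r}\quad\mbox{are small}.
\end{equation}
In particular $X_r$ converges in the norm $\av{|\cdot|^2}^{1/2}$, at an algebraic rate. By~\eqref{e.screened} and uniqueness, its limit is $X$.

\smallskip

We turn to the linearized equation. Under~(A1), since $D\a$ is bounded, we may decrease $\gamma$ so that $2(1+\gamma)\leq p$. Let $\A_r:=D\a(X_r,\cdot)$. For $e$ in the canonical basis, define $\psi_{r,e}$ by
\[
S_r\psi_{r,e}=\nabla\cdot J_{r,e},\qquad J_{r,e}:=\A_r^{\mathsf T}(e+\nabla\psi_{r,e}),
\]
and write $\psi_r:=(\psi_{r,e})_e$. The next lemma is a quantitative form of Tartar's oscillating test function argument; compare~\cite{GO2,AFK1}.

\begin{lemma}\label{l.lin}
Assume~{\rm(A1)}. Then $\ah$ is differentiable and, with $\Ah:=D\ah(\xi)$,
\[
\eta_r:=\sum_e\left([\psi_{r,e}/r]_{3r}+[J_{r,e}-\Ah{}^{\mathsf T}e]_{-,r}\right)\quad\mbox{is small}.
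\]
For every bump $g$ on $B=B_r(x)$, $v\in H^1(B)$ and $q\in L^2(B;\Rd)$ with $\nabla\cdot q\in L^2(B)$,
\begin{multline}\label{e.key}
\Big|\fint_Bg\,(q-\Ah\nabla v)\Big|\leq C\eta_r\big([\nabla v]_r+[q]_r+r[\nabla\cdot q]_r\big)(x)\\
+C\fint_B(1+|\nabla\psi_r|)\,|q-\A_r\nabla v| .
\end{multline}
The same statements hold with $\A_r$ and $\Ah$ replaced throughout by their transposes.
\end{lemma}

\begin{proof}
Lemma~\ref{l.det} gives $[\nabla_r\psi_r]_{p,r}\leq C$. By H\"older's inequality,
\begin{equation}\label{e.holder}
[F(e+\nabla\psi_{r,e})]_r\leq C[F]_{1,r}^c\quad\mbox{for every matrix field with }|F|\leq2\Lambda .
\end{equation}
If $\a=\a'$ outside $V$, then $|\A_r(\a)-\A_r(\a')|\leq C\mathbf 1_V+C|X_r(\a)-X_r(\a')|^\gamma$. By~\eqref{e.holder} and Lemma~\ref{l.det}, the families $\nabla_r\psi_r$ and $J_{r,e}$ are therefore stable. As above, $[\psi_r/r]_{3r}$ and $[J_{r,e}-\av{J_{r,e}}]_{-,r}$ are small. Define $\Ah_r$ by $\Ah{}_r^{\mathsf T}e:=\av{J_{r,e}}$. We have
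\begin{multline*}
(S_{2r}-\nabla\cdot\A_{2r}^{\mathsf T}\nabla)(\psi_{2r,e}-\psi_{r,e})\\
=(S_r-S_{2r})\psi_{r,e}+\nabla\cdot(\A_{2r}-\A_r)^{\mathsf T}(e+\nabla\psi_{r,e}).
\end{multline*}
Thus Lemma~\ref{l.det}, \eqref{e.small} and~\eqref{e.holder} give $|\Ah_{2r}-\Ah_r|\leq Cr^{-\alpha}$.

Let $\widetilde\psi_{r,e}$ be defined like $\psi_{r,e}$, with $\A_r$ in place of its transpose. Testing each equation with the solution of the other gives $\av{\A_r(e+\nabla\widetilde\psi_{r,e})}=\Ah_re$. By~(A1), \eqref{e.apriori} and Lemma~\ref{l.det}, $\widetilde\psi_{r,e}$ is the derivative of $\xi\mapsto\phi_r$ in the direction $e$, with a remainder of order $1+\gamma$. Hence $\Ah_r=D\av{Q_r}$. These matrices converge locally uniformly in $\xi$, so $\ah$ is differentiable and $|\Ah_r-\Ah|\leq Cr^{-\alpha}$. This shows that $\eta_r$ and its transposed version are small.

For~\eqref{e.key}, we may assume that $v$ has mean zero on $B$. Let $\psi:=\psi_{r,e}$ and $J:=J_{r,e}-\Ah{}^{\mathsf T}e$. Then
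\[
e\cdot(q-\Ah\nabla v)=J\cdot\nabla v-\nabla\psi\cdot q+(e+\nabla\psi)\cdot(q-\A_r\nabla v),
\]
and integration by parts gives
\[
\int g\,(J\cdot\nabla v-\nabla\psi\cdot q)=-\int v\,(\nabla g\cdot J+gS_r\psi)+\int\psi\,(\nabla g\cdot q+g\nabla\cdot q).
\]
The claim follows from Poincar\'e's inequality for $v$.
\end{proof}

The last ingredient is a bound for sums. If $Z_i$ are independent and centered, then
\begin{equation}\label{e.sum}
Z_i=\O_s(\theta_i)\ \mbox{for all $i$}\quad\implies\quad\sum Z_i=\O_s\Big(C\big(\textstyle\sum\theta_i^2\big)^{1/2}\Big).
\end{equation}
For $s\in(1,2)$ this is the usual Laplace transform bound; see~\cite[Appendix~A]{AKM2}. By the Marcinkiewicz-Zygmund inequality it also holds for bounds of type $\O$, and for $L^m(\P)$ norms with $m\geq2$. We say that a field $F$ is \emph{$r$-local} if, for all $x$ and $K\geq1$, almost surely,
\[
\big[F-\E[F\,|\,\F_{B_{Kr}(x)}]\big]_r(x)\leq Cr^Ce^{-cK}.
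\]
It suffices to check this with any $\F_{B_{Kr}(x)}$-measurable field in place of the conditional expectation. Taking $V=\Rd\setminus B_{Kr}(x)$, we see that $F_r$ is $r$-local if $(F_r)$ is stable.

\begin{lemma}\label{l.sum}
Let $s\in(1,2)$ and $\theta\geq r^{-d}$. Let $F$ be $r$-local, and suppose that $\fint_BgF=\O_s(\theta)$ for every ball $B$ of radius $r$ and bump $g$ on $B$. Then, for every Schwartz function $g$,
\[
g*(F-\E F)=\O_s\big(C\theta r^{d/2}\log^d(2r)\,|g|_r\big),\qquad|g|_r:=\sum_{j=0}^{d+2}r^j\|\nabla^jg\|_{L^2}.
\]
The same holds with $\O$ in place of $\O_s$.
\end{lemma}

\begin{proof}
By a partition of unity, write $g(x-\cdot)=\sum_y\lambda_yg_y$, where $y$ runs over a lattice of spacing $cr$ and $g_y$ is a bump on $B_r(y)$. By Sobolev's inequality we can arrange that $\sum\lambda_y^2\leq Cr^{-d}|g|_r^2$. Let $K_j:=2^jC_0\log(2r)$ and
\[
Z_y:=\fint_{B_r(y)}g_yF,\qquad Z_y^j:=\E\big[Z_y\,|\,\F_{B_{K_jr}(y)}\big],\qquad Z_y^{-1}:=\E Z_y .
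\]
If $C_0$ is large, then $Z_y^j-Z_y^{j-1}=\O_s(C\theta\exp(-2^j))$ for all $j\geq0$. This is the hypothesis when $j=0$ and follows from locality when $j\geq1$. For fixed $j$ these centered variables split, by~(P2), into $CK_j^d$ families of independent variables. We apply~\eqref{e.sum} to each family, with the weights $|B_r|\lambda_y$, and sum over the families and over $j$.
\end{proof}

Note that $|g^{(t)}|_r\leq Ct^{-d/2}$ for $t\geq r$.

\begin{proof}[Proof of Theorem~\ref{t.clt}]
We define the commutator and its increments by
\[
\Xi_r:=Q_r-\Ah X_r,\qquad I_r:=\Xi_{2r}-\Xi_r .
\]
Both are $r$-local, and~\eqref{e.screened} reads
\begin{equation}\label{e.comm}
(S_r-\nabla\cdot\Ah\nabla)\phi_r=\nabla\cdot\Xi_r .
\end{equation}
The operator on the left has symbol $r^{-2}\mathsf s(rk)$, where
\[
\mathsf s(k):=\widehat\rho(k)^2+k\cdot\Ah k\geq c(1+|k|^2).
\]
It is therefore invertible on tempered distributions, and
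\begin{equation}\label{e.Gamma}
f_r=\Gamma^{(r)}*\Xi_r,\qquad\widehat\Gamma(k):=\big(\widehat\rho(k)^2-\tfrac14\widehat\rho(2k)^2\big)\frac{ik}{\mathsf s(k)} .
\end{equation}
Here $\Gamma$ is a Schwartz function with zero integral. Let $\theta_r$ be the least number such that $\theta_r\geq r^{-d/2}$ and $f_r=\O_s(\theta_r)$. It is at most $C$, by~\eqref{e.apriori}.

\step1 We show that, for some $\alpha\in(0,1]$ and every bump $g$ on $B=B_r(x)$,
\begin{equation}\label{e.gain}
\fint_BgI_r=\O_s(Cr^{-\alpha}\theta_r).
\end{equation}
Let $Z:=([\nabla_rw_r]_{p,5r}+[f_r]_r)(x)$. By~\eqref{e.w} and~\eqref{e.small}, $Z=\O_s(C\theta_r)$ and $Z$ is small. We apply~\eqref{e.key} to $v=w_r$ and $q=Q_{2r}-Q_r$. Here $r\nabla\cdot q=rS_{2r}w_r-f_r$, and $|q-\A_r\nabla v|\leq C|\nabla w_r|^{1+\gamma}$ by~(A1). Since $2(1+\gamma)\leq p$, we obtain
\[
\Big|\fint_BgI_r\Big|\leq C\left(\eta_r(x)+Z^\gamma\right)Z\leq Cr^{-\alpha}Z+C\mathbf 1_E,\qquad\P[E]\leq C\exp(-r^\nu),
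\]
where we choose $\nu\in(sd/2,d)$. As $\mathbf 1_E=\O_s(Cr^{-\nu/s})$ and $\nu/s>d/2$, this gives~\eqref{e.gain} after decreasing $\alpha$.

\step2 We close the iteration. Write $\Xi_R=\Xi_1+\sum_{r<R}I_r$ and apply Lemma~\ref{l.sum} to each term. Together with~\eqref{e.periodic}, this gives, for every Schwartz function $g$,
\[
g^{(R)}*(\Xi_R-\av{\Xi_R})=\O_s\Big(CR^{-d/2}\Big(1+\sum_{r<R}r^{-\alpha/2}r^{d/2}\theta_r\Big)\Big).
\]
By~\eqref{e.Gamma}, the numbers $y_r:=r^{d/2}\theta_r$ thus satisfy $y_R\leq C+C\sum_{r<R}r^{-\alpha/2}y_r$. The sum is over powers of two, so $y_R\leq C\prod_r(1+Cr^{-\alpha/2})\leq C$. We have proved that
\begin{align}
[\nabla_rw_r]_{p,r}&=\O_s(Cr^{-d/2}),\label{e.opt1}\\
\fint_BgI_r&=\O_s(Cr^{-d/2-\alpha})&&\mbox{for bumps $g$ on $B=B_r(x)$},\label{e.opt2}\\
g^{(R)}*(\Xi_R-\av{\Xi_R})&=\O_s(CR^{-d/2})&&\mbox{for Schwartz functions $g$}.\label{e.opt3}
\end{align}

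\step3 We pass to the corrector. Let $H_R:=\nabla(S_R-\nabla\cdot\Ah\nabla)^{-1}\nabla\cdot$. By~\eqref{e.comm},
\begin{equation}\label{e.H}
X_R-\xi=H_R(\Xi_R-\av{\Xi_R}),\qquad Q_R-\av{Q_R}=(\mathrm{Id}+\Ah H_R)(\Xi_R-\av{\Xi_R}).
\end{equation}
Given $t\geq1$, take $R\in[t,2t)$. Then $H_Rg^{(t)}=\widetilde g^{(R)}$, with $\widetilde g$ in a bounded set of Schwartz functions. So~\eqref{e.opt3} bounds the convolutions of both fields in~\eqref{e.H} with $g^{(t)}$. For $r\geq R$, \eqref{e.opt1} and~\eqref{e.down} give
\[
|g^{(t)}*(X_{2r}-X_r)|+|g^{(t)}*(Q_{2r}-Q_r)|=\O_s\big(Ct^{-d/2}(t/r)^\kappa\big),
\]
and also $|\av{Q_{2r}-Q_r}|\leq Cr^{-d/2}$. Summing over $r\geq R$ proves the theorem.
\end{proof}

\section{The linearization argument}\label{s.lin}

In this section we assume~(A2) and prove Proposition~\ref{p.main}, by repeating the iteration for the derivatives of $\phi_r$ in $\xi$. As in~\cite{FN}, regularity at the unit scale is needed to multiply gradients. We use two classical estimates; see~\cite{GG,Gi}. First, there exists $\beta\in(0,\gamma)$ such that solutions of $\nabla\cdot\a(\nabla v,\cdot)=f$ in $B_2$ satisfy
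\begin{equation}\label{e.C1b}
\|\nabla v\|_{C^\beta(B_1)}\leq C\left(\|\nabla v\|_{L^2(B_2)}+\|f\|_{L^\infty(B_2)}\right).
\end{equation}
Second, if $\B$ is elliptic, then solutions of $\nabla\cdot(\B\nabla v+F)=f$ in $B_2$ satisfy
\begin{equation}\label{e.schauder}
\|\nabla v\|_{C^\beta(B_1)}\leq C\left(1+\|\B\|_{C^\beta}\right)^C\left(\|\nabla v\|_{L^2}+\|F\|_{C^\beta}+\|f\|_{L^\infty}\right),
\end{equation}
where the norms on the right are taken on $B_2$.

We call a family $(F_r)$ of stationary fields \emph{tame} if $F_r$ is $r$-local, $\|F_r\|_{C^\beta(\Rd)}\leq Cr^C$ almost surely, and
\[
\|F_r\|_{C^\beta(B_1(x))}=\O(1),\qquad[F_{2r}-F_r]_{p,r}\prec_rr^{-d/2}.
\]
Sums and products of tame families are tame, since $\|F_r\|_{L^\infty(B_r(x))}\prec_r1$. The family $(X_r)$ is tame. Indeed, \eqref{e.opt1} and~\eqref{e.down} give $[\nabla w_\ell]_1=\O(\ell^{-\kappa})$, so that $[X_r]_1=\O(1)$. Also $[X_r]_1\leq Cr^{d/2}$ and $|S_r\phi_r|\leq C$ by~\eqref{e.apriori}, and we apply~\eqref{e.C1b}. By~(A2), the families $D^j\a(X_r,\cdot)$ with $0\leq j\leq n$ are tame as well.

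\begin{lemma}\label{l.tame}
Let $(\B_r)$ be $(\A_r)$ or $(\A_r^{\mathsf T})$, and let $(F_r)$ be tame. Let $v_r$ solve $S_rv_r=\nabla\cdot q_r$, where $q_r:=\B_r\nabla v_r+F_r$. Then $(\nabla v_r)$ and $(q_r)$ are tame.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.det}, the quantities $[\nabla_rv_r]_{p,r}(x)$ and $\|S_rv_r\|_{L^\infty(B_2(x))}$ are $\O(1)$ and at most $Cr^C$. Hence $\|\nabla v_r\|_{C^\beta(\Rd)}\leq Cr^C$ by~\eqref{e.schauder}. To see that $\nabla v_r$ is $r$-local, replace $\B_r$ and $F_r$ by their conditional expectations $\B'$ and $F'$ given $\F_{B_{Kr}(x)}$, and apply Lemma~\ref{l.det} to the difference of the two solutions. The source term is $F=(\B_r-\B')\nabla v_r+F_r-F'$. It satisfies $|F|\leq Cr^C$ everywhere and $[F]_r\leq Cr^Ce^{-cK}$ on $B_{Kr/2}(x)$, which suffices.

Put $w'_r:=v_{2r}-v_r$ and $f'_r:=r(S_r-S_{2r})v_r$. We have
\begin{equation}\label{e.wprime}
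S_{2r}w'_r-\nabla\cdot(q_{2r}-q_r)=f'_r/r,\qquad q_{2r}-q_r=\B_r\nabla w'_r+G_r,
\end{equation}
where $G_r:=(\B_{2r}-\B_r)\nabla v_{2r}+F_{2r}-F_r$. Suppose that, for some $\lambda\in[0,d/2]$,
\begin{equation}\label{e.boot}
[\nabla_rw'_r]_{p,r}+[f'_r]_r\prec_rr^{-\lambda}.
\end{equation}
This is true for $\lambda=0$. We show that it then holds for $\lambda':=\min\{d/2,\lambda+\kappa,\lambda+\alpha\}$, where $\alpha>0$ is such that $\eta_r=\O(r^{-\alpha})$ in Lemma~\ref{l.lin}.

Telescoping and~\eqref{e.down} give $[\nabla v_r]_1\prec_r1+r^{d/p-\lambda}$. By~\eqref{e.schauder}, the same bound holds for $\|\nabla v_r\|_{L^\infty(B_r(x))}$. Therefore
\[
[G_r]_{p,r}\prec_rr^{-d/2}\big(1+r^{d/p-\lambda}\big)\leq2r^{-\lambda'}.
\]
Let $\Xi'_r:=q_r-\overline\B\nabla v_r$, where $\overline\B$ is $\Ah$ or its transpose accordingly. By~\eqref{e.key} and~\eqref{e.wprime}, we have $\fint_Bg(\Xi'_{2r}-\Xi'_r)\prec_rr^{-\lambda'}$ for bumps $g$ on balls $B$ of radius $r$. As in~\eqref{e.Gamma}, $f'_R=\Gamma^{(R)}*\Xi'_R$. So Lemma~\ref{l.sum} and~\eqref{e.periodic} give
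\[
f'_R\prec_R\sum_{r\leq R}(r/R)^{d/2}r^{-\lambda'}\leq CR^{-\lambda'}\log(2R).
\]
Lemma~\ref{l.det}, applied to~\eqref{e.wprime}, now yields~\eqref{e.boot} for $\lambda'$.

After finitely many steps we reach $\lambda=d/2$. Then $[\nabla w'_\ell]_1\prec_\ell\ell^{-\kappa}$ is summable, so $[\nabla v_r]_1=\O(1)$. By~\eqref{e.schauder}, $\|\nabla v_r\|_{C^\beta(B_1(x))}=\O(1)$.
\end{proof}

Let $\mathcal T_L$ be the class of Fourier multipliers whose symbols $\mathsf m$ satisfy
\[
|\nabla^j\mathsf m(k)|\leq C_j(L^{-1}+|k|)^{-1-j}\quad\mbox{for all }j\geq0.
\]

\begin{lemma}\label{l.T}
Let $(F_r)$ be tame and $T\in\mathcal T_L$. Then $T(F_L-\av{F_L})\prec_L1$. Moreover, $T(F_L-\av{F_L})=\O(\mu(L))$ if either $d\geq3$, or $d=2$ and
\begin{equation}\label{e.extra}
\fint_Bg\,(F_{2r}-F_r)=\O(r^{-1-\alpha})\quad\mbox{for all $r$ and all bumps $g$ on $B=B_r(x)$}.
\end{equation}
\end{lemma}

\begin{proof}
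By a Littlewood-Paley decomposition, $T$ is the convolution with $\sum_tt\,g_t^{(t)}$. Here $t$ runs over $2^{\mathbb Z}\cap(0,L]$, and the $g_t$ form a bounded set of Schwartz functions with Fourier transforms supported in $B_2$. The terms with $t<1$ contribute $\O(1)$, since $F_L=\O(1)$. In the others we may replace $\av{F_L}$ by $\E F_L$, by~\eqref{e.periodic}.

Write $F_L-\E F_L=\sum_{r\leq L}G_r$, where $G_r$ is the centered version of $F_r-F_{r/2}$ and $F_{1/2}:=0$. Lemma~\ref{l.sum}, when $t>r$, and~\eqref{e.down}, when $t\leq r$, give
\begin{equation}\label{e.rt}
g_t^{(t)}*G_r\prec_rt^{-d/2}\min\{1,(t/r)^\kappa\}.
\end{equation}
Summing over $r$, we get $t\,g_t^{(t)}*(F_L-\E F_L)\prec_tt^{1-d/2}$. Summing over $t$ gives the first claim and the case $d\geq3$.

Now let $d=2$, assume~\eqref{e.extra} and fix $r$. By Plancherel's theorem, the kernel $g:=\sum_{r<t\leq L}t\,g_t^{(t)}$ satisfies $|g|_r\leq C\mu(L)$. Hence $g*G_r\prec_rr^{-\alpha}\mu(L)$ by Lemma~\ref{l.sum}. For $1\leq t\leq r$, the same lemma and~\eqref{e.rt} give
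\[
t\,g_t^{(t)}*G_r\prec_r\min\left\{r^{-\alpha}(r/t)^4,(t/r)^\kappa\right\}\leq r^{-\alpha\kappa/(4+\kappa)}.
\]
There are at most $C\log(2r)$ such $t$, so the sum of all the terms over $r$ is $\O(\mu(L))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
We use the preceding results for $|\xi|\leq M+1$.

\step1 We differentiate in $\xi$. For fixed $r$, Lemma~\ref{l.det} and~\eqref{e.schauder} can be applied to successive difference quotients. They show that $\xi\mapsto\phi_r$ is $C^n$ with values in $C^{1,\beta'}(\Rd)$, for $\beta'<\beta$. For $1\leq j\leq n$,
\[
S_rD^j\phi_r=\nabla\cdot D^jQ_r,\qquad D^jQ_r=\A_r\nabla D^j\phi_r+F_r,
\]
where $F_r$ is a polynomial in the fields $D^i\a(X_r,\cdot)$, $i\leq j$, and $D^iX_r$, $i<j$. By Lemma~\ref{l.tame} and induction, $(D^jX_r)$ and $(D^jQ_r)$ are tame for $j\leq n$. In particular $\av{D^jQ_r}$ converges uniformly in $\xi$, so $\ah$ is $C^n$, with $|D^j\ah|\leq C$. Moreover, $D\phi_r(\cdot,\xi)-D\phi_r(\cdot,\xi')$ satisfies the equation of Lemma~\ref{l.det} with $f=0$ and
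\[
F=\big(\A_r(\cdot,\xi)-\A_r(\cdot,\xi')\big)DX_r(\cdot,\xi')=\O(|\xi-\xi'|).
\]
Hence $\av{DQ_r}$ is Lipschitz in $\xi$, uniformly in $r$, and so is $D\ah$.

\step2 Let $\widetilde Q:=Q_L-\av{Q_L}$. We claim that, for every $T\in\mathcal T_L$,
\begin{equation}\label{e.Tall}
|T\nabla\phi_L|+|T\widetilde Q|+|TD\nabla\phi_L|+|TD\widetilde Q|=\O(\mu(L)).
\end{equation}
For $d\geq3$ this is Lemma~\ref{l.T}. Let $d=2$. Composition with $H_L$ or $DH_L$ preserves the class $\mathcal T_L$. By~\eqref{e.H}, it is thus enough to verify~\eqref{e.extra} for the tame families $(\Xi_r)$ and $(D\Xi_r)$. For the first, this is~\eqref{e.opt2}. For the second, let $Z(\xi):=\fint_BgI_r$. Since $n=3$, the family $(D^2\Xi_r)$ is tame, so $D^2Z\prec_rr^{-1}$. Taylor's formula with step $\delta=r^{-\alpha/2}$ and~\eqref{e.opt2} give
\[
DZ\prec_r\delta^{-1}r^{-1-\alpha}+\delta r^{-1}=2r^{-1-\alpha/2}.
\]
This is~\eqref{e.extra}, with a smaller $\alpha$.

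\step3 We prove~(i). Let $\Theta:=(S_L-\Delta)^{-1}\widetilde Q$ and $(\sigma_L)_{ij}:=\partial_i\Theta_j-\partial_j\Theta_i$. By Schauder estimates, $\sigma_L$ is $C^1$ in $(x,\xi)$. We have $\nabla\cdot\sigma_L=\nabla(\nabla\cdot\Theta)-\Delta\Theta$ and $\nabla\cdot\widetilde Q=S_L\phi_L$. Hence $Q_L=\ah(\xi)+\nabla\cdot\sigma_L+\tau_L$, with
\[
\tau_L:=\av{Q_L}-\ah(\xi)+S_L(S_L-\Delta)^{-1}(\widetilde Q-\nabla\phi_L).
\]
Likewise,
\begin{equation}\label{e.phirep}
\phi_L=(S_L-\Delta)^{-1}\nabla\cdot(\widetilde Q-\nabla\phi_L).
\end{equation}
The operators $\nabla(S_L-\Delta)^{-1}$ and $LS_L(S_L-\Delta)^{-1}$ belong to $\mathcal T_L$ and do not depend on $\xi$. Also $|\av{Q_L}-\ah(\xi)|\leq CL^{-d/2}$ by~\eqref{e.opt1}. So~(i) follows from Step~1 and~\eqref{e.Tall}.

\step4 We prove~(ii). By Lemma~\ref{l.tame}, $(\nabla\psi_r)$ and $(J_{r,e})$ are tame. Lemma~\ref{l.T} and the analogue of~\eqref{e.phirep} give $\psi_r\prec_r1$. Write $J_{r,e}-\av{J_{r,e}}=(r^{-2}-\Delta)\Theta'$. Since $\nabla_r(r^{-2}-\Delta)^{-1}\in\mathcal T_r$, we have $\nabla_r\Theta'\prec_r1$, and so $[J_{r,e}-\av{J_{r,e}}]_{-,r}\prec_rr^{-1}$. Tameness also gives $|\av{J_{r,e}}-\Ah{}^{\mathsf T}e|\prec_rr^{-d/2}$. Altogether, $\eta_r\prec_rr^{-1}$.

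Finally, $[X_L-X_r]_{p,r}=\O(r^{-d/2})$ by~\eqref{e.opt1} and~\eqref{e.down}. Therefore~\eqref{e.key} gives~(ii), with $Y:=C(1+|\nabla\psi_r|)$ and $Z:=C\eta_r(x)+[Y(\A_L-\A_r)]_r(x)$.
\end{proof}

\section{The blow-up argument}

Without~(A1) there is no linearized equation. Its role is taken by Rademacher's theorem, applied to the corrector as a function of the slope. The gain in~\eqref{e.gain} is then only qualitative, which has two consequences. We must remove the logarithm from Lemma~\ref{l.sum}, and we need some uniform integrability to turn convergence in probability into a bound on moments.

\begin{proof}[Proof of Theorem~\ref{t.lip}]
By~\eqref{e.apriori}, $\xi\mapsto(X,Q)$ is a Lipschitz map into the Hilbert space $L^2(\Omega\times[0,1]^d)$. It is therefore differentiable almost everywhere. If $\a(\cdot,x)$ is differentiable, then this map is differentiable everywhere. Indeed, let $\Psi$ be the stationary gradient with mean $e$ such that $D\a(X,\cdot)\Psi$ is divergence-free. By monotonicity, the norm of $X(\cdot,\xi+te)-X-t\Psi$ is at most $\Lambda$ times that of $\a(X+t\Psi,\cdot)-\a(X,\cdot)-tD\a(X,\cdot)\Psi$. The latter is $o(t)$ by dominated convergence.

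We fix a point of differentiability $\xi$, let $\Ah:=D\ah(\xi)$, and define $\Xi_r$ and $I_r$ as before. The identities~\eqref{e.comm}, \eqref{e.Gamma} and~\eqref{e.H} remain valid. Increasing $\lambda$ and $m$, we may assume that $m\geq4$ and choose exponents with
\[
\tfrac dp<\lambda<\lambda_1<\lambda_2<\tfrac d2-\tfrac dm .
\]
For a random field $F$, write $\|F\|:=\sup_x\|F(x)\|_{L^m(\P)}$. Set
\[
\delta_r:=\big\|[\nabla_rw_r]_{p,r}\big\|,\qquad\vartheta_r:=r^{-\lambda_1}+\sum_{\ell<r}(\ell/r)^{\lambda_1}\delta_\ell .
\]
Then $r^{\lambda_1}\vartheta_r$ is nondecreasing and $\delta_r\leq C\vartheta_{2r}$. By~\eqref{e.small}, $\vartheta_r\to0$. Below, the constants $C$ and $c$ do not depend on the parameter $K$.

\step1 We show that, for every Schwartz function $g$ and $R\geq r$,
\begin{equation}\label{e.nolog}
\big\|g^{(R)}*(\Xi_r-\av{\Xi_r})\big\|\leq C(r/R)^{d/2}\vartheta_r .
\end{equation}
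Let $F_r:=(\nabla_r\phi_r,Q_r)$ and
\[
\mathcal E_r(K):=\sup_x\Big\|\big[F_r-\E[F_r\,|\,\F_{B_{Kr}(x)}]\big]_r(x)\Big\|_{L^m(\P)} .
\]
Fix $x$, $r\geq2$ and a large $K$. Let $\a'$ be a conditionally independent copy of $\a$ given $\F_{B_{Kr}(x)}$, and let $v:=\phi_r(\a)-\phi_r(\a')$. In $B_{Kr}(x)$ we have $\a=\a'$. There, $|F_r(\a)-F_r(\a')|\leq C|\nabla_rv|$ and $S_rv=\nabla\cdot\B\nabla v$ with $\B$ elliptic. Multiply $v$ by a cutoff which equals $1$ on $B_{Kr/4}(x)$ and vanishes outside $B_{Kr/4+r}(x)$. The product solves a screened equation in $\Rd$ whose source terms are supported within $3r$ of $\partial B_{Kr/4}(x)$. By Lemma~\ref{l.det},
\[
\|\nabla_rv\|_{L^2(B_r(x))}\leq Ce^{-cK}\|\nabla_rv\|_{L^2(B_{Kr/3}(x))}.
\]
Cover $B_{Kr/3}(x)$ by $CK^d$ balls $B_{r/2}(y)$ with $B_{Kr/2}(y)\subseteq B_{Kr}(x)$, and on each of them write $\phi_r=\phi_{r/2}+w_{r/2}$. An $\F_{B_{Kr/2}(y)}$-measurable field takes the same value at $\a$ and at $\a'$. With the conditional Jensen inequality, we deduce that
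\[
\mathcal E_r(K)\leq CK^de^{-cK}\left(\mathcal E_{r/2}(K)+\delta_{r/2}\right).
\]
For $K\geq C$ the prefactor is at most $2^{-d}$. Also $\mathcal E_1(K)\leq Ce^{-cK}$ by stability. By iteration,
\begin{equation}\label{e.loc}
\mathcal E_r(K)\leq Ce^{-cK}\vartheta_r\quad\mbox{for }K\geq C.
\end{equation}
We now repeat the proof of Lemma~\ref{l.sum} for $I_\ell$, with a partition into cubes of side $\ell$ and with $K_j=2^jC_0$. Using $\|[I_\ell]_\ell\|\leq C\vartheta_{2\ell}$ and~\eqref{e.loc}, we get $\|g*(I_\ell-\E I_\ell)\|\leq C\ell^{d/2}\vartheta_{2\ell}\|g\|_{L^2}$. The field $\Xi_1$ is treated in the same way. Since $\lambda_1<d/2$, summation over $\ell<r$ gives
\begin{equation}\label{e.allg}
\|g*(\Xi_r-\E\Xi_r)\|\leq Cr^{d/2}\vartheta_r\|g\|_{L^2}
\end{equation}
for every bounded, rapidly decreasing $g$. This and~\eqref{e.periodic} imply~\eqref{e.nolog}.

\step2 Let $K$ be a power of two and $R:=Kr$. We show that
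\begin{equation}\label{e.ui}
\big|\Gamma^{(R)}*(\Xi_R-\Xi_r)\big|\leq CK^d\vartheta_r+Z,\qquad\|Z\|\leq CK^{-\lambda_2}\vartheta_r .
\end{equation}
By~\eqref{e.comm}, $S_r\phi_r=\nabla\cdot G$, where $G:=g^{(r)}*(\Xi_r-\av{\Xi_r})$ and $\widehat g=\widehat\rho^{\,2}/\mathsf s$. Similarly $RS_R\phi_r=\widetilde g^{(R)}*(\Xi_r-\av{\Xi_r})$, where $\widetilde g$ has Fourier transform $K^{-2}\widehat\rho(k)^2ik/\mathsf s(k/K)$. These functions are bounded in the Schwartz class, uniformly in $K$. By~\eqref{e.nolog},
\[
\|G\|\leq C\vartheta_r,\qquad\|RS_R\phi_r\|\leq CK^{-d/2}\vartheta_r .
\]
Since $S_R(\phi_R-\phi_r)-\nabla\cdot(Q_R-Q_r)=\nabla\cdot G-S_R\phi_r$, Lemma~\ref{l.det} gives
\begin{equation}\label{e.Rr}
[\nabla_R(\phi_R-\phi_r)]_R\leq C\ee^{(R)}*\left([G]_R+[RS_R\phi_r]_R\right).
\end{equation}
In particular, for every $R\geq r$,
\begin{equation}\label{e.bounded}
\av{|X_R-X_r|^2}^{1/2}+\|RS_R\phi_R\|\leq C\vartheta_r,\qquad\mbox{and so}\qquad\av{|X-X_R|^2}^{1/2}\leq C\vartheta_r .
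\end{equation}

By~\eqref{e.Rr}, it suffices to prove a bound of the form~\eqref{e.ui} for $[G]_R$. Let $N:=CK^\tau$ with a small $\tau>0$, and let $G'(y):=\E[G(y)\,|\,\F_{B_{3Nr}(y)}]$. We apply~\eqref{e.allg} to the part of $g^{(r)}$ outside $B_{Nr}$ and~\eqref{e.loc} to the rest. This bounds $\|G-G'\|/\vartheta_r$ by a multiple of any negative power of $N$, so $\|G-G'\|\leq CK^{-d}\vartheta_r$.

Cover $B_R(x)$ by $CK^d$ balls $B_r(y_i)$ with centers on a lattice of spacing $cr$, and put $Y_i:=[G']_r(y_i)/\vartheta_r$. Then $\|Y_i\|_{L^m(\P)}\leq C$ and
\[
[G']_R(x)\leq C\vartheta_r\big(K^d+K^{-d/2}\Sigma^{1/2}\big),\qquad\Sigma:=\sum_iW_i,\qquad W_i:=Y_i^2\mathbf 1_{\{Y_i>K^d\}} .
\]
The $W_i$ split into $CN^d$ families of independent variables, and $\E W_i\leq CK^{-d}$. Rosenthal's inequality for nonnegative variables, applied to each family, gives
\[
\|\Sigma\|_{L^{m/2}(\P)}\leq CN^d\Big(\sum_i\E W_i+\Big(\sum_i\E W_i^{m/2}\Big)^{2/m}\Big)\leq CN^dK^{2d/m}.
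\]
Since $\lambda_2<\frac d2-\frac dm$, we obtain~\eqref{e.ui} if $\tau$ is small enough.

\step3 We show that, for fixed $K$ and any sequence of points $x_r$,
\begin{equation}\label{e.prob}
\vartheta_r^{-1}\,\Gamma^{(R)}*(\Xi_R-\Xi_r)(x_r)\to0\quad\mbox{in probability as }r\to\infty.
\end{equation}
By stationarity we may take $x_r\in[0,1]^d$. Let $r'$ stand for either $r$ or $R$, and set
\[
(V_r,J_r):=\vartheta_r^{-1}(X_{r'}-X,\,Q_{r'}-Q)(x_r+r\,\cdot).
\]
By~\eqref{e.bounded}, the fields $V_r$, $J_r$ and $\nabla\cdot J_r$ are bounded in $L^2(\Omega\times B)$ for every ball~$B$, uniformly in its center. It therefore suffices to show that $\int g\,(J_r-\Ah V_r)\to0$ in probability for each $g\in C_c^\infty(B)$.

For $e\in\mathbb Q^d$, define $(V_r^e,J_r^e)$ like $(V_r,J_r)$, with $(X,Q)(\cdot,\xi+\vartheta_re)$ in place of $(X_{r'},Q_{r'})$. By the choice of $\xi$, this pair differs from $(DX\,e,DQ\,e)(x_r+r\,\cdot)$ by $o(1)$ in $L^2(\Omega\times B)$. By the ergodic theorem, every subsequence thus has a further subsequence along which, almost surely,
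\begin{equation}\label{e.weak}
(V_r^e,J_r^e)\rightharpoonup(e,\Ah e)\quad\mbox{weakly in $L^2(B)$, for all }e\in\mathbb Q^d.
\end{equation}
Suppose that the claim fails. Then there are $\delta>0$ and a subsequence, along which~\eqref{e.weak} holds almost surely, such that the events
\[
\Big\{\Big|\int g\,(J_r-\Ah V_r)\Big|\geq\delta,\quad\|(V_r,J_r,\nabla\cdot J_r)\|_{L^2(B)}\leq\delta^{-1}\Big\}
\]
have probability at least $\delta$. By Fatou's lemma, some realization satisfies~\eqref{e.weak} and belongs to infinitely many of these events. Let $(V,J)$ be a weak limit point of $(V_r,J_r)$ along them.

Monotonicity of $\a$ gives $(J_r-J_r^e)\cdot(V_r-V_r^e)\geq0$. The second factor is a gradient, and the divergence of the first is bounded in $L^2(B)$. By the div-curl lemma~\cite{JKO}, $(J-\Ah e)\cdot(V-e)\geq0$ almost everywhere, for all rational $e$ and hence for all~$e$. Taking $e=V(y)-te'$ and letting $t\downarrow0$, we find that $J=\Ah V$. This is a contradiction.

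\step4 We conclude. By~\eqref{e.ui}, \eqref{e.prob} and bounded convergence,
\[
\limsup_{r\to\infty}\vartheta_r^{-1}\big\|\Gamma^{(R)}*(\Xi_R-\Xi_r)\big\|\leq CK^{-\lambda_2}.
\]
By~\eqref{e.w} and~\eqref{e.Gamma}, $\delta_R\leq C\|\Gamma^{(R)}*\Xi_R\|$. With~\eqref{e.nolog}, we obtain $\limsup_r\delta_{Kr}/\vartheta_r\leq CK^{-\lambda_2}$ for every power of two $K$. Since $\lambda_1<\lambda_2$, it follows that
\[
\limsup_{r\to\infty}\frac{\vartheta_{Kr}}{\vartheta_r}=K^{-\lambda_1}\limsup_{r\to\infty}\Big(1+\sum_{\ell<K}\ell^{\lambda_1}\frac{\delta_{\ell r}}{\vartheta_r}\Big)\leq CK^{-\lambda_1}.
\]
We fix $K$ so large that the right side is less than $K^{-\lambda}$. Iterating, we get $\vartheta_r+\delta_r\leq Cr^{-\lambda}$ for all $r$. Thus~\eqref{e.opt1} and, by~\eqref{e.nolog}, also~\eqref{e.opt3} hold in $L^m(\P)$ with $\lambda$ in place of $d/2$. Step~3 of the proof of Theorem~\ref{t.clt} now applies, and the series there converges because $\lambda>d/p$.
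\end{proof}

\end{document}
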